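\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{\textbf{Random Walks in Uniformly Elliptic I.I.D.\ Environments\\ Are Diffusive in High Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nearest-neighbour random walks in i.i.d.\ random environments on $\Z^d$ whose transition probabilities are at least $\kappa/(2d)$. We show that every such walk is transient and satisfies a quenched invariance principle with nondegenerate covariance, provided $d\geq(2/\kappa)^{A_0}$ for an absolute constant $A_0$. We also obtain a heat kernel bound of almost optimal order, and an invariant measure for the environment seen from the particle whose density has all positive and negative moments. The disorder need not be small, and no symmetry or ballisticity is assumed. The proof rests on the multiplicative transformation that Q.~Xu used to remove lower order terms in periodic homogenization.
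\end{abstract}

\section{Introduction and main results}

This paper concerns the long time behaviour of random walks in random environments that are not small perturbations of a homogeneous one. Let $\mathcal N=\{\pm e_1,\dots,\pm e_d\}$. An environment is a family $\omega=(\omega_x)_{x\in\Z^d}$ of probability vectors on $\mathcal N$. The walk $(X_n)$ in $\omega$ is the Markov chain with transition probabilities
\[
p(x,x+e)=\omega_x(e),\qquad x\in\Z^d,\ e\in\mathcal N .
\]
Its law when started at $x$ is $P_x^\omega$, and $p_n(x,y)=P_x^\omega(X_n=y)$. The environment has law $\PP$, with expectation $\EE$.

It is a long-standing conjecture that for $d\geq3$ the walk is transient and obeys a central limit theorem whenever the environment is i.i.d.\ and uniformly elliptic. The question of transience goes back to S.~Kalikow \cite{Ka}; see \cite{BS,Ze} for surveys. We prove the conjecture when the dimension is large in terms of the ellipticity constant alone. Our assumptions are the following:
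\begin{itemize}
\item the independence condition
\begin{equation}\label{a:1}
\text{the vectors }\omega_x,\ x\in\Z^d,\text{ are i.i.d.\ under }\PP;
\end{equation}
\item the uniform ellipticity condition
\begin{equation}\label{a:2}
\omega_x(e)\geq\frac{\kappa}{2d}\quad\text{for }x\in\Z^d\text{ and }e\in\mathcal N,\quad\text{where }\kappa\in(0,1];
\end{equation}
\item the dimension condition
\begin{equation}\label{a:3}
d\geq(2/\kappa)^{A_0},\quad\text{where $A_0$ is a sufficiently large absolute integer.}
\end{equation}
\end{itemize}
Condition \eqref{a:2} says that the walk makes a simple random walk step with probability $\kappa$. The law governing the remaining steps is arbitrary. For instance, one may put an independent uniformly oriented arrow at each site and let the walk follow it with probability $1-\kappa$, with $\kappa$ as small as one likes. The local drift then has length $1-\kappa$ at every site, while the velocity is zero.

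Our starting point is the work of Q.~Xu \cite{Xu} on periodic operators of the form $-\mathrm{div}(A\nabla+V)+B\nabla+c$. He introduced a corrector $\Phi_{\eps,0}$ for the term $V$, equal to the identity on the boundary, and wrote $u_\eps=\Phi_{\eps,0}v_\eps$. The estimates of M.~Avellaneda and F.~Lin \cite{AL} for operators without lower order terms then apply to $v_\eps$. The errors are absorbed because a crude nonuniform estimate diverges more slowly than another quantity decays.

The forward equation $u_{n+1}(y)=\sum_xu_n(x)p(x,y)$ is a lattice version of $\partial_tu=\mathrm{div}(A\nabla u+Vu)$ with a random $V$. We take as corrector its solution with initial data $1$,
\begin{equation}\label{def:Phi}
\Phi_n(y)=\sum_{x\in\Z^d}p_n(x,y),
\end{equation}
and make the transformation
\begin{equation}\label{T}
u_n=\Phi_nv_n .
\end{equation}
The function $v_n$ satisfies an energy identity in which the drift no longer appears. Hence J.~Nash's method \cite{Na} for equations in divergence form applies wherever $\Phi_n$ is bounded above and below. Unlike in the periodic case, such bounds are the main difficulty, since the environment contains traps of all sizes.

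We now state the results.

\begin{thm}[Corrector estimates]\label{thm:1}
Assume \eqref{a:1}--\eqref{a:3}. Then for all $n\geq0$ and $t\geq d^{300}$,
\begin{equation}\label{pri:1}
\PP\big(\Phi_n(0)\notin[t^{-1},t]\big)\leq2\exp\Big(-\frac{(d\log t)^2}{20}\Big).
\end{equation}
\end{thm}

The proof is an induction on time scales, which runs as follows:
\[
\text{weak decay of }p_n\ \Longrightarrow\ \text{bounds on }\Phi_n^{\pm1}\ \overset{\eqref{T}}{\Longrightarrow}\ \text{strong decay of }p_n\ \Longrightarrow\ \text{weak decay of }p_{n^3}.
\]
Here weak decay means order $n^{-20}$ with overwhelming probability, and strong decay means order $n^{-d/5}$ with probability $3/4$. The last implication uses a nonuniform estimate, valid in every i.i.d.\ environment, which says that $\Phi_n$ is at most of order $n^2$ (Lemma \ref{lem:apriori}). Its exponent does not depend on $d$, so in high dimensions it is beaten by the decay obtained from \eqref{T}.

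\begin{thm}[Heat kernel estimates]\label{thm:2}
Assume \eqref{a:1}--\eqref{a:3}. For every $\eta>0$ there is a random variable $\mathcal C_\eta$, with finite moments of all orders under $\PP$, such that
\begin{equation}\label{pri:2}
p_n(0,y)\leq\mathcal C_\eta\,n^{-\frac d2+\eta}\qquad\text{for all }n\geq1\text{ and }y\in\Z^d.
\end{equation}
In particular, the walk is transient for $\PP$-a.e.\ $\omega$.
\end{thm}

By Theorem \ref{thm:4} below, the exponent $d/2$ cannot be increased. For $d\geq3$, transience was proved by C.~Sabot \cite{Sa1} for Dirichlet environments, and by E.~Baur and E.~Bolthausen \cite{BB} for small reflection invariant perturbations of simple random walk.

Let $(\tau_x\omega)_y=\omega_{x+y}$. The environment seen from the particle is the Markov chain $\tau_{X_n}\omega$, with transition operator $\Pi f(\omega)=\sum_e\omega_0(e)f(\tau_e\omega)$.

\begin{thm}[Invariant measure]\label{thm:3}
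Assume \eqref{a:1}--\eqref{a:3}. There is a unique $\Pi$-invariant probability measure $\QQ\ll\PP$. It is ergodic and equivalent to $\PP$, and its density $\Phi$ satisfies $\EE\Phi^q<\infty$ for every $q\in\R$. For $\PP$-a.e.\ $\omega$, we have $P_0^\omega$-a.s.
\[
\frac{X_n}{n}\to v:=\EE_\QQ\sum_{e\in\mathcal N}\omega_0(e)\,e .
\]
\end{thm}

Such measures were constructed for balanced environments by G.~Lawler \cite{La}, for Dirichlet environments in \cite{Sa2}, and under a ballisticity condition in \cite{BCR}. B.~Fehrman \cite{Fe} treated small isotropic perturbations of Brownian motion. For general uniformly elliptic i.i.d.\ environments, N.~Berger \cite{Be} showed that there is at most one nonzero limiting velocity when $d\geq5$. The recent preprints \cite{O1,O2} establish the directional zero--one law, and show that directional transience implies ballisticity. We therefore do not claim the law of large numbers as new. These results on directional behaviour leave open the transience and the fluctuations of a walk with zero velocity.

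\begin{thm}[Quenched invariance principle]\label{thm:4}
Assume \eqref{a:1}--\eqref{a:3}. There is a deterministic positive definite matrix $\Sigma$ such that, for $\PP$-a.e.\ $\omega$, the law under $P_0^\omega$ of
\[
\Big(\frac{X_{\lfloor nt\rfloor}-\lfloor nt\rfloor v}{\sqrt n}\Big)_{t\geq0}
\]
converges weakly in the Skorohod space to that of a Brownian motion with covariance $\Sigma$. Moreover, for every $\eta>0$ and $n\geq1$,
\begin{equation}\label{pri:4}
\big\|E_0^\omega X_n-nv\big\|_{L^2(\QQ)}\leq Cn^\eta,
\end{equation}
where $C$ depends only on $d,\kappa$ and $\eta$.
\end{thm}

Earlier invariance principles need additional structure.
\begin{itemize}
\item J.~Bricmont and A.~Kupiainen \cite{BK} treated small isotropic perturbations of simple random walk in $d\geq3$, and A.-S.~Sznitman and O.~Zeitouni \cite{SZ} treated the corresponding diffusions. E.~Baur \cite{Ba} considered small reflection invariant perturbations that are balanced in one direction.
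\item Balanced environments were studied in \cite{La}, and ballistic walks with moment bounds on the regeneration times in \cite{BZ,RS2}.
\item The closest high-dimensional result is that of E.~Bolthausen, A.-S.~Sznitman and O.~Zeitouni \cite{BSZ}. It requires the projection of the walk onto several coordinates to be an ordinary random walk, unaffected by the environment.
\end{itemize}
Theorem \ref{thm:4} needs none of these hypotheses, and it covers $v=0$ and $v\neq0$ by one argument.

Several other tools are borrowed. The functions \eqref{def:Phi} are the densities used in S.~Kozlov's method \cite{Ko}. Nash inequalities with a time-dependent reference measure appear in \cite{SCZ}. The path counting in Lemma \ref{lem:apriori} is in the spirit of the tree graph bounds of \cite{AN}. Lemma \ref{lem:lower} is M.~Talagrand's argument for lower tails, which was used for directed polymers in \cite{CH}. The variance estimate in Lemma \ref{lem:resolvent} follows the approach of \cite{GO} for reversible models.

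Finally, the dimension in \eqref{a:3} depends on $\kappa$. We do not settle the conjecture in low dimensions, or in a fixed dimension for arbitrarily small $\kappa$. No attempt is made to optimize $A_0$.

\section{Preliminaries}

Let $B_r=\{x\in\Z^d:|x|_\infty\leq r\}$, so that $|B_r|\leq r^{2d}$ for $r\geq3$. Let $T_S=\inf\{n\geq0:X_n\in S\}$, and let $\pi_k$ be the law of simple random walk after $k$ steps. For functions on $\Z^d$, $\|\cdot\|_q$ is the $\ell^q$ norm. We set
\[
H_n(y)=\sup_{x\in\Z^d}p_n(x,y),
\]
which is at most $1$ and nonincreasing in $n$. By \eqref{a:2} and the Markov property,
\begin{equation}\label{f:basic}
p_k(x,y)\geq\kappa^k\pi_k(y-x),\qquad\Phi_{m+n}(y)=\sum_z\Phi_m(z)p_n(z,y).
\end{equation}
For fixed $n$, the variable $\Phi_n(0)$ is bounded and depends on finitely many $\omega_x$. Translation invariance gives, for $f\geq0$,
\begin{equation}\label{f:mt}
\EE\sum_zp_n(x,z)f(\tau_z\omega)=\EE\big[\Phi_n(0)f\big],\qquad\text{and in particular}\quad\EE\Phi_n(z)=1 .
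\end{equation}

\begin{remark}[Choice of constants]\label{rm:const}
Put
\[
n_0=d^{100},\qquad\eps(t)=\exp\big(-(d\log t)^2\big),
\]
so that $\eps(t^a)=\eps(t)^{a^2}$. By \eqref{a:3} we have $d\geq2^{A_0}$. Thus, by increasing $A_0$ finitely many times, we may assume that $d$ exceeds any absolute constant that occurs below. For any given absolute $C\geq1$, we may therefore use
\begin{equation}\label{f:eps}
t^{Cd}\eps(t)^{1/C}\leq t^{-2}\quad(t\geq2),\qquad\quad\exp(-t^{1/20})\leq\eps(t)^C\quad(t\geq n_0).
\end{equation}
The second bound holds because $t^{1/20}\geq d^2t^{3/100}$ for $t\geq n_0$.

Condition \eqref{a:3} also gives $(\kappa/2)^{A_0}\geq1/d$, and hence $\omega_x(e)\geq d^{-2}$. For $t\geq d$ define
\[
k(t)=A_0\lfloor\log t/\log d\rfloor .
\]
The integer $k=k(t)$ satisfies $(\kappa/2)^k\geq1/t$ and $k\geq\log t/\log d$. Consequently
\begin{equation}\label{f:k}
A_0\leq k\leq t,\qquad\frac{\kappa^k}{2}\geq\frac1t,\qquad\exp\big(-(dk)^3\big)\leq\eps(t)^{100},
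\end{equation}
where the last inequality uses $d\geq100\log^2d$.
\end{remark}

Fix $m\geq0$. We consider nearest-neighbour paths $\gamma=(\gamma_m,\dots,\gamma_0)$ ending at $\gamma_0=0$, indexed backwards in time, with weight $w(\gamma)=\prod_{i=1}^mp(\gamma_i,\gamma_{i-1})$. Then
\begin{equation}\label{f:paths}
\sum_\gamma w(\gamma)=\Phi_m(0),\qquad\sum_{\gamma:\,\gamma_i=z}w(\gamma)=\Phi_{m-i}(z)p_i(z,0).
\end{equation}
For $n\geq1$, call two paths $\gamma,\gamma'$ \emph{$n$-compatible} if $\gamma_i=\gamma'_j$ implies $\max\{i,j\}<n$. Let $Z_q(m,n)$ be the sum of $w(\gamma^1)\cdots w(\gamma^q)$ over all $q$-tuples of pairwise $n$-compatible paths.

\begin{lemma}[A nonuniform estimate]\label{lem:apriori}
Assume \eqref{a:1}. For all $m\geq0$ and $n,q\geq1$,
\begin{equation}\label{pri:Z}
\EE Z_q(m,n)\leq q!\,n^{2q}.
\end{equation}
In particular,
\begin{equation}\label{pri:apriori}
\EE\Phi_m(0)^q\leq q!\,(m+1)^{2q},\qquad\PP\big(\Phi_m(0)>t\big)\leq2\exp\Big(-\frac{t}{2(m+1)^2}\Big).
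\end{equation}
\end{lemma}

\begin{proof}
We have $\EE Z_1=1$ by \eqref{f:mt}. Let $q\geq2$ and fix $\gamma^1,\dots,\gamma^{q-1}$. Let $S$ be the set of their sites, and let $S'=\{\gamma^l_j:l<q,\ j<n\}$. Then $0\in S$ and $|S'|\leq qn$.

Any further path $\gamma$ visits $S$. If it is $n$-compatible with the fixed paths, then its first entrance into $S$ occurs at an index $i<n$ and at a site of $S'$. So the total weight of these paths is at most
\[
Y=\sum_{0\leq i\leq\min\{n-1,m\}}\ \sum_{z\in S'}\ \sum_{x\in\Z^d}P_x^\omega\big(T_S=m-i,\ X_{m-i}=z\big).
\]
The innermost sum is at most $\Phi_{m-i}(z)$, so $\EE Y\leq qn^2$. Moreover, $Y$ depends only on $(\omega_x)_{x\notin S}$, while the weights of the fixed paths depend only on $(\omega_x)_{x\in S}$. By independence, $\EE Z_q\leq qn^2\,\EE Z_{q-1}$. This proves \eqref{pri:Z}.

Any two paths are $(m+1)$-compatible, so $Z_q(m,m+1)=\Phi_m(0)^q$. This gives the moment bound. Summing the exponential series, we get $\EE\exp\big(\Phi_m(0)/(2(m+1)^2)\big)\leq2$, and the tail bound follows.
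\end{proof}

We shall use two standard inequalities for product measures. Let $\omega^z$ be obtained from $\omega$ by resampling $\omega_z$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that
\begin{equation}\label{f:ES}
\Var F\leq\sum_z\EE\big(F(\omega)-F(\omega^z)\big)_+^2 .
\end{equation}
It extends to countably many variables by martingale convergence. For finitely many variables and an event $\mathcal B$, let
\[
d_T(\omega,\mathcal B)=\sup_{\alpha\geq0,\ \|\alpha\|_2\leq1}\ \inf_{\omega'\in\mathcal B}\ \sum_z\alpha_z\mathbf 1\{\omega_z\neq\omega'_z\}.
\]
Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta} states that
\begin{equation}\label{f:Ta}
\PP(\mathcal B)\,\PP\big(d_T(\cdot,\mathcal B)\geq r\big)\leq e^{-r^2/4}.
\end{equation}

\begin{lemma}\label{lem:lower}
Assume \eqref{a:1}. Let $F$ and a finite family $a_z\geq0$ be bounded continuous functions of finitely many coordinates of $\omega$. Suppose that for all $\omega,\omega'$,
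\begin{equation}\label{f:onesided}
F(\omega')\geq F(\omega)-\sum_za_z(\omega)\mathbf 1\{\omega_z\neq\omega'_z\},
\end{equation}
and that $\EE\|a\|_2^2\leq\sigma^2$ with $\sigma>0$. Then for $r\geq4\sigma$,
\[
\PP(F\leq\EE F-r)\leq2\exp\Big(-\frac{r^2}{64\sigma^2}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{f:ES}, $\Var F\leq\sigma^2$. So the event $\mathcal A=\{F\geq\EE F-2\sigma,\ \|a\|_2\leq2\sigma\}$ has probability at least $1/2$. Let $\mathcal B=\{F\leq\EE F-r\}$. For $\omega\in\mathcal A$ and $\omega'\in\mathcal B$, the sum in \eqref{f:onesided} is at least $r/2$. Taking $\alpha=a(\omega)/(2\sigma)$, we find that $d_T(\cdot,\mathcal B)\geq r/(4\sigma)$ on $\mathcal A$. Now apply \eqref{f:Ta}.
\end{proof}

\section{The transformed equation \& deterministic estimates}

In this section the environment is fixed and satisfies $\omega_x(e)\geq d^{-2}$.

\begin{thm}[Nash estimate]\label{thm:nash}
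Let $N,R\geq1$ be integers and let $K\geq1$. Suppose that
\begin{equation}\label{f:good}
K^{-1}\leq\Phi_n(x)\leq K\qquad\text{for }0\leq n\leq2N\text{ and }x\in B_{4N}.
\end{equation}
Then
\begin{equation}\label{pri:nash}
\sup_yp_{2N}(0,y)\leq K\exp\Big(-\frac{N}{4d^3K^2R^2}\Big)+2K^4R^{-d}.
\end{equation}
In particular, if $N\geq n_0$ and \eqref{f:good} holds with $K=N^{1/10}$, then
\begin{equation}\label{pri:nash2}
\sup_yp_{2N}(0,y)\leq N^{-d/5}.
\end{equation}
\end{thm}

\begin{proof}
For finitely supported $g$ put
\[
\mathcal D(g)=\sum_x\sum_{i=1}^d\big(g(x+e_i)-g(x-e_i)\big)^2 .
\]
Let $\bar g$ be the average of the translates $g(\cdot+2z)$ over $z\in\{0,\dots,R-1\}^d$. Each translate is within $\ell^2$ distance $R(d\,\mathcal D(g))^{1/2}$ of $g$, and $\|\bar g\|_2^2\leq R^{-d}\|g\|_1^2$. Therefore
\[
\|g\|_2^2\leq2dR^2\mathcal D(g)+2R^{-d}\|g\|_1^2 .
\]
Suppose that $g\geq0$ is supported in $B_{3N}$, that $n\leq2N$, and that $\sum\Phi_ng\leq1$. Then $\|g\|_1\leq K$ and $\sum\Phi_ng^2\leq K\|g\|_2^2$, so
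\begin{equation}\label{f:nashineq}
\frac{\mathcal D(g)}{2Kd^2}\geq\mu\Big(\sum_x\Phi_n(x)g(x)^2-2K^3R^{-d}\Big),\qquad\text{where }\mu=\frac1{4d^3K^2R^2}.
\end{equation}

We now make the transformation \eqref{T}. Write $p_n(0,\cdot)=\Phi_nv_n$ for $0\leq n\leq N$. Both $p_n(0,\cdot)$ and $\Phi_n$ solve the forward equation, so
\begin{equation}\label{f:transformed}
\sum_x\Phi_n(x)p(x,z)\big(v_n(x)-v_{n+1}(z)\big)=0\qquad\text{for every }z .
\end{equation}
Let $E_n=\sum\Phi_nv_n^2$. Expanding the square and using \eqref{f:transformed}, we obtain
\[
E_n-E_{n+1}=\sum_{x,z}\Phi_n(x)p(x,z)\big(v_n(x)-v_{n+1}(z)\big)^2\geq\frac{\mathcal D(v_n)}{2Kd^2}.
\]
For the inequality we paired the terms $x=z\pm e_i$ and used $(a-c)^2+(b-c)^2\geq(a-b)^2/2$. Since $\sum\Phi_nv_n=1$ and $E_0=1$, iterating \eqref{f:nashineq} gives
\begin{equation}\label{f:EN}
E_N\leq e^{-\mu N}+2K^3R^{-d}.
\end{equation}

Next fix $y\in B_{2N}$. For $N\leq n\leq2N$ let $f_n=K^{-1}p_{2N-n}(\cdot,y)$ and $E'_n=\sum\Phi_nf_n^2$. Then $f_n$ is supported in $B_{3N}$, $\sum\Phi_nf_n=\Phi_{2N}(y)/K\leq1$, and $E'_{2N}\leq1$. As $f_n(x)=\sum_zp(x,z)f_{n+1}(z)$, we have in the same way
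\[
E'_{n+1}-E'_n=\sum_{x,z}\Phi_n(x)p(x,z)\big(f_{n+1}(z)-f_n(x)\big)^2\geq\frac{\mathcal D(f_{n+1})}{2Kd^2}.
\]
Iterating backwards shows that $E'_N$ also satisfies \eqref{f:EN}. The estimate \eqref{pri:nash} now follows from
\[
p_{2N}(0,y)=K\sum_x\Phi_N(x)v_N(x)f_N(x)\leq K(E_NE'_N)^{1/2}.
\]

For \eqref{pri:nash2} take $R=\lceil N^{1/4}\rceil$. Then $\mu N\geq N^{3/10}/(16d^3)\geq N^{1/4}$. So the right side of \eqref{pri:nash} is at most $N^{1/10}e^{-N^{1/4}}+2N^{2/5-d/4}$, and we use \eqref{f:eps}.
\end{proof}

\begin{cor}\label{cor:srw}
If $A_0$ is large enough, then $\|\pi_k\|_\infty\leq(dk)^{-10^6}$ for all $k\geq A_0$.
\end{cor}

\begin{proof}
The norm $\|\pi_k\|_\infty$ is nonincreasing in $k$. For simple random walk $\Phi_n\equiv1$. If $k\geq2n_0$, we apply \eqref{pri:nash2} with $N=\lfloor k/2\rfloor$ and note that $dk\leq N^2$.

If $A_0\leq k<2n_0$, then $dk\leq d^{102}$. Let $j=103\cdot10^6$ and take $A_0\geq2j$. The steps of a closed path can be matched into pairs of opposite steps. Hence
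\[
\|\pi_k\|_\infty\leq\|\pi_{2j}\|_\infty=\pi_{2j}(0)\leq(2j-1)!!\,(2d)^{-j}\leq(j/d)^j\leq d^{-102\cdot10^6},
\]
provided $d\geq j^{103}$.
\end{proof}

The next lemma is a form of Doeblin's argument. It shows that it is enough to spread out a small fraction of the mass.

\begin{lemma}\label{lem:doeblin}
Let $1\leq L\leq n$ be integers, and let $\theta\in(0,1]$ and $\rho>0$. Suppose that for each $x\in B_n$ there is a probability measure $\nu_x$ on $\Z^d$ with $p_L(x,\cdot)\geq\theta\nu_x$ and $\|\nu_x\|_\infty\leq\rho$. Then
\[
H_n(0)\leq(1-\theta)^{\lfloor n/L\rfloor}+\rho\max_{i\leq n}\Phi_i(0).
\]
\end{lemma}

\begin{proof}
Let $i+L\leq n$. If $x\notin B_n$, then $p_{i+L}(x,0)=0$. If $x\in B_n$, then
\[
p_{i+L}(x,0)=\theta\sum_y\nu_x(y)p_i(y,0)+\sum_y\big(p_L(x,y)-\theta\nu_x(y)\big)p_i(y,0)\leq\theta\rho\,\Phi_i(0)+(1-\theta)H_i(0).
\]
Take the supremum over $x$, iterate from $H_0(0)=1$, and use the monotonicity of $H_i(0)$.
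\end{proof}

\section{Corrector estimates \& heat kernel estimates}

From now on we assume \eqref{a:1}--\eqref{a:3}. We shall prove by induction on $n\geq n_0$ the statement
\begin{equation}\tag{$\mathrm S_n$}
\PP\big(H_n(0)>n^{-20}\big)\leq\eps(n).
\end{equation}

\begin{lemma}[Upper bound for the corrector]\label{lem:upper}
Suppose that $(\mathrm S_i)$ holds for $n_0\leq i\leq M$. Then for $m\leq M$ and $t\geq n_0^3$,
\begin{equation}\label{pri:upper}
\PP\big(\Phi_m(0)>t\big)\leq\eps(t)^{1/20}.
\end{equation}
In particular, $\|\Phi_m(0)\|_{L^4(\PP)}\leq2n_0^3$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the supremum of $\eps(t)^{-1/20}\,\PP(\Phi_m(0)>t)$ over $m\leq M$ and $t\geq n_0^3$. It is finite, because each $\Phi_m(0)$ is bounded. Fix such $m$ and $t$. Put $n=\lfloor t^{1/3}\rfloor\geq n_0$ and $q=\lfloor n/3\rfloor$, and let
\[
\mathcal G=\Big\{H_i(0)\leq i^{-20}\ \text{ and }\ \max_{z\in B_i}\Phi_{m-i}(z)\leq i^{12}\ \text{ for all }n\leq i\leq m\Big\}.
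\]
Since $\eps(i^{12})^{1/20}\leq\eps(i)^7$, the hypothesis and the definition of $\Lambda$ give
\begin{equation}\label{f:Gc}
\PP(\mathcal G^c)\leq\sum_{i\geq n}\big(\eps(i)+\Lambda\,i^{2d}\eps(i)^7\big).
\end{equation}

Let $I$ be the sum of $w(\gamma)w(\gamma')$ over the pairs of paths of length $m$ that are not $n$-compatible. Up to exchanging the two paths, such a pair has $\gamma_i=\gamma'_j$ for some $i\geq n$ and $j\leq i$. By \eqref{f:paths} and \eqref{f:basic},
\begin{align*}
I&\leq2\sum_{i=n}^m\sum_{j=0}^i\sum_z\Phi_{m-i}(z)p_i(z,0)\,\Phi_{m-j}(z)p_j(z,0)\\
&\leq2\Phi_m(0)\sum_{i=n}^m(i+1)H_i(0)\max_{z\in B_i}\Phi_{m-i}(z).
\end{align*}
So $I\leq n^{-2}\Phi_m(0)$ on $\mathcal G$, and on this event
\[
\Phi_m(0)^q\leq Z_q(m,n)+\binom q2I\,\Phi_m(0)^{q-2}\leq Z_q(m,n)+\Phi_m(0)^{q-1}.
\]
If in addition $\Phi_m(0)>t$, it follows that $Z_q(m,n)\geq n^{3q}/2$. By \eqref{pri:Z}, this has probability at most $2(q/n)^q\leq2\cdot3^{-q}$.

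Together with \eqref{f:Gc} and \eqref{f:eps}, we obtain
\[
\PP\big(\Phi_m(0)>t\big)\leq\frac{1+\Lambda}2\,\eps(n)^{4/5}\leq\frac{1+\Lambda}2\,\eps(t)^{1/20},
\]
where the last step uses $t\leq n^4$. Hence $\Lambda\leq(1+\Lambda)/2$, which proves \eqref{pri:upper}. The $L^4$ bound follows by integration.
\end{proof}

\begin{lemma}[Lower tails]\label{lem:conc}
Suppose that $(\mathrm S_i)$ holds for $n_0\leq i\leq M$. Let $m\leq M$, $t\geq d$, $k=k(t)$ and $\rho>0$. Let $F$ be either of the functions
\[
F_1=\sum_y\pi_k(y)\Phi_m(y),\qquad F_2=\sum_y\min\Big\{\rho,\ \sum_x\pi_k(x)p_m(x,y)\Big\}.
\]
Then $\PP\big(F\leq\EE F-\tfrac14\big)\leq\eps(t)^{100}$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_k$, $s=\|\pi\|_\infty$ and $h_i=\EE[\Phi_i(0)H_i(0)]\leq1$. For $n_0\leq i\leq M$, the hypothesis and \eqref{pri:apriori} give
\[
h_i\leq i^{-20}+2(i+1)^2\eps(i)^{1/2}\leq2i^{-20}.
\]
Hence
\begin{equation}\label{f:sumh}
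\sum_{i=0}^M(i+1)h_i^{1/4}\leq2n_0^2 .
\end{equation}
By translation invariance we also have
\begin{equation}\label{f:l2}
\EE\sum_yp_i(0,y)^2=\EE\sum_xp_i(x,0)^2\leq h_i .
\end{equation}

If $\omega$ and $\omega'$ agree outside a set $S$, then every path avoiding $S$ has the same weight in both environments. Thus \eqref{f:onesided} holds when $a_z$ is an upper bound for the total weight of the paths that visit $z$. For $F_2$ we also use that $\min\{\rho,\cdot\}$ is nondecreasing and $1$-Lipschitz.

For $F_1$ we may take $a_z=\sum_{i=0}^ma_{z,i}$, where $a_{z,i}=\Phi_{m-i}(z)\sum_yp_i(z,y)\pi(y)$. Shifting $z$ to the origin gives
\[
\EE\sum_za_{z,i}^2=\EE\big[\Phi_{m-i}(0)^2\,Y_i\big],\qquad Y_i=\sum_z\Big(\sum_yp_i(0,y)\pi(y+z)\Big)^2 .
\]
By Young's inequality, $Y_i\leq\|p_i(0,\cdot)\|_2^2$ and $Y_i\leq\|\pi\|_2^2\leq s$. So $\EE Y_i^2\leq sh_i$ by \eqref{f:l2}. The Cauchy--Schwarz and Minkowski inequalities, Lemma \ref{lem:upper} and \eqref{f:sumh} now yield
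\[
\big(\EE\|a\|_2^2\big)^{1/2}\leq\sum_{i=0}^m2n_0^3(sh_i)^{1/4}\leq4n_0^5s^{1/4}.
\]

For $F_2$ we may take $a_z=\sum_{i=0}^ma_{z,i}$, where now
\[
a_{z,i}=\sum_x\pi(x)p_i(x,z)\leq\min\{H_i(z),\,s\Phi_i(z)\}.
\]
Apply this bound to one factor of $a_{z,i}^2$. By \eqref{f:mt} and \eqref{pri:apriori},
\[
\EE\sum_za_{z,i}^2\leq\min\big\{h_i,\ 2s(i+1)^4\big\}\leq(2sh_i)^{1/2}(i+1)^2 .
\]
Hence $(\EE\|a\|_2^2)^{1/2}\leq4n_0^2s^{1/4}$, again by \eqref{f:sumh}.

In both cases Corollary \ref{cor:srw} allows us to apply Lemma \ref{lem:lower} with $\sigma=(dk)^{-2}$ and $r=1/4$. The resulting bound is $2\exp(-(dk)^4/1024)\leq\exp(-(dk)^3)$, and we conclude by \eqref{f:k}.
\end{proof}

\begin{cor}\label{cor:twosided}
Suppose that $(\mathrm S_i)$ holds for $n_0\leq i\leq M$. Then for $m\leq M$ and $t\geq n_0^3$,
\[
\PP\big(\Phi_m(0)\notin[t^{-1},t]\big)\leq2\eps(t)^{1/20}.
\]
\end{cor}

\begin{proof}
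Let $k=k(t)$. If $m<k$, then $\Phi_m(0)\geq\kappa^m\geq1/t$. Otherwise \eqref{f:basic} and \eqref{f:k} give
\[
\Phi_m(0)\geq\frac2t\sum_y\pi_k(y)\Phi_{m-k}(y).
\]
The sum has mean $1$, so Lemma \ref{lem:conc} shows that $\PP(\Phi_m(0)<1/t)\leq\eps(t)^{100}$. The upper tail is \eqref{pri:upper}.
\end{proof}

\begin{thm}\label{thm:induction}
The statement $(\mathrm S_n)$ holds for every $n\geq n_0$.
\end{thm}

\begin{proof}
Let $n\geq n_0$, and assume $(\mathrm S_i)$ for $n_0\leq i<n$. We claim that the hypothesis of Lemma \ref{lem:doeblin} holds, outside an event of probability at most $\eps(n)/2$, with
\begin{equation}\label{f:claim}
L\leq3n^{1/3},\qquad\theta\geq n^{-1/3},\qquad\rho=n^{-100}.
\end{equation}
By \eqref{pri:apriori}, the probability that $\max_{i\leq n}\Phi_i(0)>n^3$ is at most $2(n+1)e^{-n/8}\leq\eps(n)/2$. So the claim and Lemma \ref{lem:doeblin} imply that
\[
H_n(0)\leq\exp(-n^{1/3}/4)+n^{-97}\leq n^{-20}
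\]
with probability at least $1-\eps(n)$, which is $(\mathrm S_n)$. We prove the claim in two cases.

\emph{Case 1: $n\leq n_0^{100}=d^{10^4}$.} Take $L=A_0\leq d$, $\theta=1/d$ and $\nu_x=\pi_{A_0}(\cdot-x)$. Since $\kappa^{A_0}\geq1/d$, \eqref{f:basic} gives $p_L(x,\cdot)\geq\theta\nu_x$ in every environment. By Corollary \ref{cor:srw}, $\|\nu_x\|_\infty\leq d^{-10^6}\leq n^{-100}$.

\emph{Case 2: $n>n_0^{100}$.} Let $N=\lfloor n^{1/3}\rfloor$, $M=2N$ and $K=N^{1/10}$. Then $M<n\leq N^4$ and $K\geq n_0^3$. By Corollary \ref{cor:twosided} and \eqref{f:eps}, the condition \eqref{f:good} fails with probability at most
\[
(2N+1)(4N)^{2d}\cdot2\eps(N)^{1/2000}\leq\frac14 .
\]
Theorem \ref{thm:nash} and translation invariance therefore give
\[
\EE\sum_y\min\big\{N^{-d/5},\,p_{2N}(x,y)\big\}\geq\frac34\qquad\text{for every }x .
\]
Let $k=k(N)$, and put
\[
g(y)=\min\Big\{N^{-d/5},\ \sum_x\pi_k(x)p_{2N}(x,y)\Big\},\qquad F=\sum_yg(y).
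\]
By concavity of the minimum, $\EE F\geq3/4$. Lemma \ref{lem:conc} then gives
\[
\PP(F\leq1/2)\leq\eps(N)^{100}\leq\eps(n)^6 .
\]

On $\{F>1/2\}$, the probability measure $\nu_0=g/F$ satisfies $\|\nu_0\|_\infty\leq2N^{-d/5}\leq n^{-100}$. Moreover, by \eqref{f:basic} and \eqref{f:k},
\[
p_{k+2N}(0,\cdot)\geq\kappa^kg\geq\frac{\kappa^k}2\,\nu_0\geq\frac1N\,\nu_0 .
\]
We take $L=k+2N\leq3N$ and $\theta=1/N$, and apply the same argument at each $x\in B_n$. The total exceptional probability is at most $n^{2d}\eps(n)^6\leq\eps(n)/2$. This proves the claim.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{thm:1}}]
By Theorem \ref{thm:induction}, Corollary \ref{cor:twosided} applies for every $M$. Since $n_0^3=d^{300}$, this is \eqref{pri:1}.
\end{proof}

The constant $A_0$ is now fixed. In the rest of the paper, $C$ may depend on $d$, $\kappa$ and the exponents involved.

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{thm:2}}]
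Choose $\delta\in(0,1/4)$ with $(2d+4)\delta\leq\eta/2$. Let $K=N^\delta$ and $R=\lceil N^{1/2-2\delta}\rceil$. By Theorem \ref{thm:1}, the probability that \eqref{f:good} fails decays faster than any power of $N$. When \eqref{f:good} holds, \eqref{pri:nash} gives $\sup_yp_{2N}(0,y)\leq CN^{-d/2+\eta/2}$.

We also have $p_n\leq1$ and $\sup_yp_{n+1}(0,y)\leq2d\sup_yp_n(0,y)$. It follows that for every $q<\infty$,
\[
\Big\|n^{\frac d2-\eta}\sup_yp_n(0,y)\Big\|_{L^q(\PP)}\leq Cn^{-\eta/2}.
\]
For $q>2/\eta$ the $q$th powers are summable in $n$. So the supremum over $n$ of the variables on the left is an admissible $\mathcal C_\eta$. Finally, \eqref{pri:2} gives $\sum_np_n(0,0)<\infty$ almost surely.
\end{proof}

\section{Invariant measure \& invariance principle}

We use the following theorem of Kozlov \cite{Ko}; see also \cite[Theorem 1.2]{BS}. \emph{Assume \eqref{a:1} and \eqref{a:2}, and let $\QQ\ll\PP$ be a $\Pi$-invariant probability measure. Then $\QQ$ is equivalent to $\PP$, it is the only such measure, and the chain $\tau_{X_n}\omega$ started from $\QQ$ is ergodic.}

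\begin{proof}[\textbf{\upshape Proof of Theorem \ref{thm:3}}]
By Theorem \ref{thm:1}, $\sup_n\EE[\Phi_n(0)^q+\Phi_n(0)^{-q}]<\infty$ for every $q\geq1$. So the averages $n^{-1}\sum_{i<n}\Phi_i(0)$ converge weakly in $L^2(\PP)$, along a subsequence, to some $\Phi\geq0$ with $\EE\Phi=1$.

For bounded $f$, \eqref{f:mt} gives $\EE[\Phi_i(0)f]=\EE\,\Pi^if$. Hence $\EE[\Phi\,\Pi f]=\EE[\Phi f]$, and $\QQ=\Phi\PP$ is invariant. By Mazur's lemma, $\Phi$ is an almost sure limit of convex combinations of the $\Phi_i(0)$. Since $t^q+t^{-q}$ is convex, Fatou's lemma gives $\EE[\Phi^q+\Phi^{-q}]<\infty$.

Kozlov's theorem gives uniqueness and ergodicity. Finally, $X_n-\sum_{i<n}\sum_e\omega_{X_i}(e)e$ is a martingale with bounded increments, so the law of large numbers follows from the ergodic theorem.
\end{proof}

Fix a unit vector $\xi\in\R^d$. For $\lambda\in(0,1]$ put
\[
b(\omega)=\sum_e\omega_0(e)\,e\cdot\xi-v\cdot\xi,\qquad\chi_\lambda=\sum_{n\geq0}(1+\lambda)^{-n-1}\Pi^nb .
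\]
Then $|b|\leq2$, $|\chi_\lambda|\leq2/\lambda$, $\EE_\QQ\chi_\lambda=0$, and
\begin{equation}\label{f:resolvent}
(1+\lambda)\chi_\lambda-\Pi\chi_\lambda=b .
\end{equation}

\begin{lemma}\label{lem:resolvent}
For every $\eta>0$ we have $\|\chi_\lambda\|_{L^2(\QQ)}\leq C\lambda^{-\eta}$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
Write $\chi=\chi_\lambda$ and $W=1+\sum_e(\chi\circ\tau_e-\chi)^2$. By the invariance of $\QQ$ and \eqref{f:resolvent},
\[
\frac12\EE_\QQ\sum_e\omega_0(e)(\chi\circ\tau_e-\chi)^2=\EE_\QQ\big[\chi(\chi-\Pi\chi)\big]\leq\EE_\QQ[b\chi].
\]
Together with \eqref{a:2}, this gives
\begin{equation}\label{f:energy}
\EE_\QQ W\leq C\big(1+\|\chi\|_{L^2(\QQ)}\big).
\end{equation}

We next estimate the effect on $\chi$ of changing one site. Let $G_\lambda=\sum_n(1+\lambda)^{-n-1}p_n$ and $U(x)=\chi(\tau_x\omega)$. Suppose that $\omega'$ satisfies \eqref{a:2} and differs from $\omega$ only at $y$. We mark the corresponding objects with a prime. Subtracting the equations \eqref{f:resolvent} for the bounded functions $U'$ and $U$, we find
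\begin{equation}\label{f:onesite}
U'(0)-U(0)=G'_\lambda(0,y)\sum_e\big(\omega'_y(e)-\omega_y(e)\big)\big(e\cdot\xi+U(y+e)-U(y)\big).
\end{equation}
The function $\varphi(x)=E_x^\omega(1+\lambda)^{-T_{\{y\}}}\leq1$ does not depend on $\omega_y$. By the Markov property,
\[
G_\lambda(0,y)=\frac{\varphi(0)}{\sum_e\omega_y(e)\big(1+\lambda-\varphi(y+e)\big)}.
\]
Hence $G'_\lambda(0,y)\leq(2d/\kappa)G_\lambda(0,y)$. Now \eqref{f:ES}, \eqref{f:onesite} and translation invariance give
\begin{equation}\label{f:var}
\Var_\PP\chi\leq C\sum_y\EE\big[G_\lambda(0,y)^2\,W\circ\tau_y\big]\leq C\,\EE[\Gamma W],\qquad\Gamma=\sum_x\Big(\sum_{n\geq0}p_n(x,0)\Big)^2 .
\end{equation}
By Minkowski's inequality, $\Gamma^{1/2}\leq\sum_n(\Phi_n(0)H_n(0))^{1/2}$. Theorem \ref{thm:induction} gives $\|H_n(0)\|_{L^q(\PP)}\leq Cn^{-20}$ for $n\geq1$ and every $q<\infty$. With Theorem \ref{thm:1}, this shows that $\Gamma$ has finite moments of all orders.

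Let $\mathcal G=\{\max(\Gamma,\Phi,\Phi^{-1})\leq\lambda^{-\eta/3}\}$. Then $\PP(\mathcal G^c)$ decays faster than any power of $\lambda$, while $\chi^2+W\leq C\lambda^{-2}$. So $\mathcal G^c$ contributes at most $C$ to each expectation below. Using $\EE_\QQ\chi=0$, \eqref{f:var} and \eqref{f:energy} in turn, we obtain
\begin{align*}
\|\chi\|_{L^2(\QQ)}^2\leq\EE\big[\Phi(\chi-\EE\chi)^2\big]&\leq\lambda^{-\eta/3}\Var_\PP\chi+C\\
&\leq C\lambda^{-\eta}\,\EE_\QQ W\leq C\lambda^{-\eta}\big(1+\|\chi\|_{L^2(\QQ)}\big).
\end{align*}
This proves the lemma.
\end{proof}

To conclude we use a criterion of F.~Rassoul-Agha and T.~Sepp\"al\"ainen \cite[Theorem 2]{RS1}, which builds on work of Maxwell--Woodroofe and Derriennic--Lin. For nearest-neighbour walks it reads as follows. \emph{Let $\QQ$ be invariant and ergodic for $\Pi$, and suppose that $\|E_0^\omega X_n-nv\|_{L^2(\QQ)}=O(n^\alpha)$ for some $\alpha<1/2$. Then for $\QQ$-a.e.\ $\omega$ the rescaled walk of Theorem \ref{thm:4} converges in law to a Brownian motion. Its covariance $\Sigma$ is given by}
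\begin{equation}\label{f:Sigma}
\xi\cdot\Sigma\xi=\lim_{\lambda\to0}\EE_\QQ\sum_e\omega_0(e)\big(e\cdot\xi+\chi_\lambda\circ\tau_e-m_\lambda\big)^2,\qquad m_\lambda=\sum_e\omega_0(e)\big(e\cdot\xi+\chi_\lambda\circ\tau_e\big).
\end{equation}

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{thm:4}}]
By \eqref{f:resolvent},
\[
\big(E_0^\omega X_n-nv\big)\cdot\xi=\sum_{i<n}\Pi^ib=\lambda\sum_{i<n}\Pi^i\chi_\lambda+\chi_\lambda-\Pi^n\chi_\lambda .
\]
Take $\lambda=1/n$. Since $\Pi$ is a contraction on $L^2(\QQ)$, the right side has norm at most $3\|\chi_\lambda\|_{L^2(\QQ)}$. Lemma \ref{lem:resolvent} now gives \eqref{pri:4}. The criterion above yields the invariance principle for $\QQ$-a.e.\ $\omega$, and hence for $\PP$-a.e.\ $\omega$.

It remains to show that $\Sigma$ is positive definite. Let
\[
D_i=2\xi_i+\chi_\lambda\circ\tau_{e_i}-\chi_\lambda\circ\tau_{-e_i}.
\]
Pairing the terms $e=\pm e_i$, we see that the expectation in \eqref{f:Sigma} is at least $\frac{\kappa}{4d}\sum_i\EE[\Phi D_i^2]$. Since $\PP$ is translation invariant, $\EE D_i=2\xi_i$. The Cauchy--Schwarz inequality therefore gives $4\xi_i^2\leq\EE[\Phi D_i^2]\,\EE[\Phi^{-1}]$. Hence
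\[
\xi\cdot\Sigma\xi\geq\frac{\kappa}{d\,\EE[\Phi^{-1}]}>0
\]
for every unit vector $\xi$.
\end{proof}

\end{document}
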